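\documentclass{amsart}
\usepackage{amssymb, mathrsfs, enumerate}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand\PP{\mathbb{P}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\cC{\mathscr{C}}
\newcommand\cX{\mathscr{X}}
\newcommand\trdeg{\operatorname{trdeg}}
\newcommand\codim{\operatorname{codim}}
\newcommand\mult{\operatorname{mult}}

\begin{document}

\title{Resolution of singularities near Albanese's bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Albanese's method gives every $d$-dimensional variety a birational model whose points have multiplicity at most $d!$; this accounts for the hypothesis $p>3!$ in Abhyankar's resolution of threefolds in characteristic $p$. We show that in any dimension a quadratic multiple of this bound suffices: over an algebraically closed field of characteristic $p>d(3d-2)\cdot d!$, every $d$-dimensional variety is the target of a projective birational morphism from a smooth variety, which turns a given closed subset into a simple normal crossing divisor. For fourfolds the condition is $p>960$.
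\end{abstract}

\maketitle

\section{Introduction}

Hironaka's theorem \cite{hironaka} implies that, given a variety $X$ in characteristic $0$ and a closed subset $Z\subsetneq X$, there is a projective birational morphism $X'\to X$ such that $X'$ is smooth and the inverse image of $Z$ is a simple normal crossing divisor. In characteristic $p$, Abhyankar \cite{abhyankar} resolved threefolds over algebraically closed fields when $p>3!$, and Cossart and Piltant \cite{cossart-piltant} removed the restriction on $p$. In higher dimension one has de Jong's alterations \cite{dejong}, whose degree can be taken to be a power of $p$ \cite{temkin}, but we know of no published theorem that resolves all fourfolds in even one positive characteristic. Spreading out Hironaka's theorem does not help, since the primes that one has to discard depend on the equations of $X$.

Abhyankar's bound comes from the method of Albanese \cite{albanese}, as extended by Artin (see \cite{abhyankar,lipman}): by projecting repeatedly from points of high multiplicity, one reaches a model whose points have multiplicity at most $d!$, where $d=\dim X$. To go further Abhyankar needs embedded resolution of surfaces, and the analogue of this is not available for $d\ge4$.

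There is a different approach in characteristic $0$, due to Abramovich and de Jong \cite{abramovich-dejong}, and to Bogomolov and Pantev \cite{bogomolov-pantev}. One fibers $X$ in curves, makes the family stable over a Galois cover of the base, resolves the base by induction, and takes the quotient by the Galois group. In characteristic $p$ this breaks down, because the cover is usually wildly ramified. A bound on the multiplicities does not prevent this, see Example~\ref{ex:wild}.

Our Theorem~\ref{thm:fibration} says that for $p>d(3d-2)\cdot d!$ the fibration can be chosen so that the cover is tame. We run Albanese's process keeping track of the Euler characteristic of a general curve section, in addition to its degree. The main difficulty is then to control \emph{all} the fibers of a general linear projection without losing a factor exponential in $d$. We do this by showing that each fiber behaves like a general curve section for some linear subsystem of codimension at most $3(d-1)$. Hence each fiber retains so much of the Euler characteristic of the generic one that there is no room for monodromy of order $p$.

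Resolution of singularities for $p>d(3d-2)\cdot d!$ follows, see Theorem~\ref{thm:resolution}; for this step we use the argument of \cite{abramovich-dejong}, together with Gabber's theorem on tame group actions. This is not the whole resolution problem: we obtain nothing for smaller primes and, as in \cite{abramovich-dejong,bogomolov-pantev}, our resolution may modify the smooth locus of $X$.

\section{Notations and conventions}

We work over an algebraically closed field $k$ of characteristic $p>3$. Varieties are integral and separated. A \emph{function field} is a finitely generated extension of $k$, and its dimension is its transcendence degree. A finite Galois extension of function fields is \emph{tame} if its inertia groups at all divisorial valuations have order prime to $p$. A \emph{toroidal pair} is a normal variety with a reduced divisor, which is \'etale locally isomorphic to a toric variety with its toric boundary.

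A \emph{marked curve} over a field $K\supseteq k$ is a pair $(\Gamma,\Sigma)$, where $\Gamma$ is a smooth, projective, geometrically connected curve, and $\Sigma\subset\Gamma$ is a divisor, \'etale over $K$ and of degree $n\ge3$. Its \emph{weight} is $2g-2+n$, where $g$ is the genus of $\Gamma$. Its \emph{level field} is the smallest Galois extension of $K$ over which the points of $\Sigma$ and the $3$-torsion points of the Jacobian become rational.

By \cite[2.24]{dejong}, the moduli space of smooth $n$-pointed curves of genus $g$ with a level $3$ structure is open in a projective scheme $\overline M$, over which the universal curve extends to a stable $n$-pointed curve. In particular, a marked curve has stable reduction at every discrete valuation of its level field that is trivial on $k$.

If $k_0\subseteq k$ is a subfield and $W$ is a subspace of a vector space defined over $k_0$, we write $\trdeg_{k_0}W$ for the transcendence degree over $k_0$ of the field of definition of $W$. We say that $W$ is \emph{generic} over $k_0$ if this equals the dimension of the Grassmannian.

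\section{The fibration theorem}\label{sec:fibration}

In this section $k$ is uncountable, so that generic subspaces exist over each of its countable subfields.

\begin{theorem}\label{thm:fibration}
Let $F$ be a function field of dimension $d\ge2$, and $S\subset F^*$ a finite set. Assume that $p>d(3d-2)\cdot d!$. Then there exist a function field $F_0\subset F$ of dimension $d-1$ and a marked curve $(\Gamma,\Sigma)$ over $F_0$ with $F_0(\Gamma)=F$, such that the elements of $S$ are units on $\Gamma\smallsetminus\Sigma$ and the level field is tame over $F_0$.
\end{theorem}

Even a double point can make a fibration wild, for arbitrarily large $p$.

\begin{example}\label{ex:wild}
Fiber the surface $z^2=x^p-y^{p+1}$ by the function $u=y+ax$, where $a\in k^*$. The generic fiber is the hyperelliptic curve $z^2=x^p-(u-ax)^{p+1}$ over $k(u)$. The polynomial on the right is separable, and $p$ of its roots have $u$-adic valuation $(p+1)/p$. Thus wild inertia acts nontrivially on the $2$-torsion of the Jacobian, and the curve does not acquire stable reduction over any tame extension.
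\end{example}

The proof of Theorem~\ref{thm:fibration} will take up the remainder of the section. We start with a numerical criterion for tameness. It rests on two classical facts: monodromy acts faithfully on the stable reduction, and curves of small genus have no automorphisms of order $p$.

\begin{lemma}\label{lem:degeneration}
Let $R\supseteq k$ be a strictly henselian DVR with fraction field $K$. Let $(\Gamma,\Sigma)$ be a marked curve over $K$, with weight $w$ and level field $L$.
\begin{enumerate}[\upshape(1)]
\item If $w<p-2$, then $[L:K]$ is prime to $p$.
\item Let $\cC$ be a smooth $R$-scheme whose generic fiber is birational to $\Gamma$, and whose special fiber is a geometrically irreducible curve. Let $C$ be the smooth projective model of the geometric special fiber, and $g'$ its genus. Suppose given finitely many units on $\cC$ which are also units on $\Gamma\smallsetminus\Sigma$, and suppose that the number $n'$ of points of $C$ at which one of them has a zero or a pole is at least $3$. Set $w'=2g'-2+n'$. Then $w'\le w$, and if $w-w'<p-2$ then $[L:K]$ is prime to $p$.
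\end{enumerate}
\end{lemma}

\begin{proof}
Let $R_L$ be the valuation ring of $L$, let $\cX$ be the stable pointed model over $R_L$, and $\cX_0$ its geometric special fiber. The residue field of $R$ is separably closed, so $G=\operatorname{Gal}(L/K)$ acts on $\cX_0$ by automorphisms over the base field. Denote by $\Gamma_i$ the normalizations of the components of $\cX_0$, by $g_i$ their genera, and by $n_i\ge1$ the number of points of $\Gamma_i$ that are special, that is, marked or lying over a node. The integers $w_i=2g_i-2+n_i$ are positive, and their sum is $w$.

In the situation of (2), the special fiber of $\cC\otimes_RR_L$ defines a $G$-invariant valuation of $L(\Gamma)$, and $G$ acts trivially on its residue field. We claim that this valuation is centered at a component of the special fiber of $\cX$. Otherwise, geometrically, it lies in the formal fiber of a closed point. With the marked points removed this is an open disc, a punctured open disc or an open annulus \cite[\S2]{bosch-lutkebohmert}. On such a domain, with coordinate $z$, each of the given functions has the form $az^m(1+h)$ with $|h|<1$. Hence $C$ is rational and $n'\le2$, a contradiction.

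So $C$ is one of the $\Gamma_i$, say $\Gamma_0$, and $G$ acts trivially on it. The given functions are units at the generic point of $\Gamma_0$ and on $\Gamma\smallsetminus\Sigma$, hence at all nonspecial points of $\Gamma_0$. Therefore $w'\le w_0\le w$.

Let $I$ be the set of all indices in case (1), and the set of nonzero indices in case (2). Under either numerical hypothesis we have $\sum_{i\in I}w_i<p-2$. Suppose that $\sigma\in G$ has order $p$. Since $|I|<p$ and $n_i\le w_i+2<p$ for $i\in I$, the element $\sigma$ preserves each $\Gamma_i$ and fixes its special points. If $g_i=0$ there are at least three of these, so $\sigma$ is trivial on $\Gamma_i$. If $g_i>0$ and $\sigma$ is not trivial on $\Gamma_i$, each fixed point contributes $(m+1)(p-1)$ to the different, for some $m\ge1$. As there is at least one fixed point, the Riemann--Hurwitz formula gives $2g_i\ge p-1$. Then $w_i\ge p-2$, which is impossible.

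Thus $\sigma$ acts trivially on $\cX_0$, and so it fixes the points of $\Sigma$. It also acts trivially on the subspace $H^1(\cX_0,\ZZ/3)$ of $H^1(\Gamma_{\overline K},\ZZ/3)$, which contains its own orthogonal for the Weil pairing \cite[Expos\'e~IX, 2.4]{sga7}. Its action on the $3$-torsion of the Jacobian is therefore unipotent, hence trivial, because $p\ne3$. This contradicts the definition of $L$.
\end{proof}

From now on $F$, $d$ and $S$ are as in the theorem. Choose a smooth affine model $U$ of $F$, embedded in an affine space by nonconstant functions $f_1,\dots,f_m$. We enlarge $S$ so that it contains all the $f_i$ and $f_i-1$, and shrink $U$ so that the elements of $S$ are units on $U$.

Let $C$ be an integral curve in $U$, over $k$ or over an algebraically closed extension. We set $w(C)=2g-2+n$, where $g$ is the genus of its smooth projective model, and $n$ is the number of points of this model at which some element of $S$ has a zero or a pole. Some $f_i$ is nonconstant on $C$ and takes the values $0$, $1$ and $\infty$ on the model, so $n\ge3$ and $w(C)>0$.

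If $V\subset F$ is a nonzero finite-dimensional $k$-subspace, let $k(V)$ be the field generated by the ratios of its elements. We call $V$ \emph{big} if $F$ is finite over $k(V)$, and \emph{separating} if it is also separable. Let $\PP(V)$ be the space of hyperplanes in $V$, and write $V_y$ for the hyperplane corresponding to a point $y$. If $V$ is big, we denote by $X_V$ the normalization in $F$ of the closure of the image of $U\dashrightarrow\PP(V)$, and by $\phi\colon X_V\to\PP(V)$ the resulting finite morphism. On $X_V$ we write $M$ for the pullback of the hyperplane class, and $D$ for the reduced divisor formed by the zeros and poles of the elements of $S$.

Set $\deg V=M^d$. The lower bound for the degree of a nondegenerate variety gives
\begin{equation}\label{eq:degree}
\deg V\ge[F:k(V)]\,(\dim V-d).
\end{equation}
The hyperplane $V_y$ is big unless $\phi(X_V)$ is a cone with vertex $y$; when it is big we have
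\begin{equation}\label{eq:mult}
\deg V-\deg V_y=\mult_y\phi_*[X_V].
\end{equation}

\begin{definition}
Let $V$ be separating, and let $A\subset V$ be a subspace of dimension $d-1$, generic over a countable field of definition of all the data. By Bertini's theorem \cite[Th\'eor\`eme~6.10]{jouanolou}, the curve cut out by $A$ on $X_V$ is irreducible and generically smooth. It defines a curve $C$ in $U$, and we set
\[
w(V)=w(C),\qquad \Phi(V)=w(V)+\deg V.
\]
\end{definition}

Any two generic subspaces are conjugate under an automorphism of $k$, so these positive integers depend only on $V$.

\begin{lemma}\label{lem:monotone}
If $W\subseteq V$ are separating, then $\deg W\le\deg V$ and $w(W)\le w(V)$.
\end{lemma}

\begin{proof}
The first inequality follows from \eqref{eq:mult}. For the second, choose a dense open subset $U'$ common to $U$, $X_V$ and $X_W$, on which the elements of $V$ are regular, some element of $W$ is a unit, and the map to $\PP(W)$ is unramified. Take $a_1,\dots,a_{d-1}\in W$ and $b_1,\dots,b_{d-1}\in V$ whose coordinates are algebraically independent over a field of definition. Consider the subscheme of $U'\otimes_kk[[u]]$ defined by the equations $a_i+ub_i=0$. Its special fiber is a smooth irreducible curve of weight $w(W)$, and it is smooth over $k[[u]]$ along this fiber. Its geometric generic fiber has weight $w(V)$. After a finite extension of $k[[u]]$ the generic fiber is birational to a smooth projective curve on which the zeros and poles of the elements of $S$ are rational points, and Lemma~\ref{lem:degeneration}(2) applies.
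\end{proof}

The next lemma is a form of Bertini's theorem for linear sections that need not be generic.

\begin{lemma}\label{lem:bertini}
Let $W$ be separating, and assume that every prime divisor of $X=X_W$ is separable over its image in $\PP(W)$. Then
\begin{equation}\label{eq:adjunction}
w(W)=\bigl(K_X+D+(d-1)M\bigr)\cdot M^{d-1}.
\end{equation}
Furthermore, let $k_1\subset k$ be a countable algebraically closed field of definition of $U$, $S$ and $W$. Let $A\subset W$ be a subspace of dimension $d-1$ such that
\begin{equation}\label{eq:general}
\trdeg_{k_1}W'\ge j(d-1)\quad\text{whenever $A\subseteq W'\subset W$ and $j=\codim_WW'\le3$.}
\end{equation}
Then the subscheme $C\subset X$ cut out by $A$ is a smooth connected curve, transverse to $D$, not contained in any proper closed subset defined over $k_1$, and $w(C)=w(W)$. Condition \eqref{eq:general} holds if $A$ is generic over $k_1$.
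\end{lemma}

\begin{proof}
We have $C=\phi^{-1}(\Lambda)$, where $\Lambda\subset\PP(W)$ is the linear space defined by $A$. Condition \eqref{eq:general} says that, for $j\le3$, a family of $(j-1)$-planes defined over $k_1$ and of dimension less than $j(d-1)$ has no member contained in $\Lambda$.

Choose a reduced divisor $Q\supseteq D$ outside of which $\phi$ is unramified. By the separability assumption, there is a closed subset $T\subset X$ of dimension at most $d-2$, outside of which $X$ and $Q$ are smooth and $\phi|_Q$ is unramified. We take both to be defined over $k_1$.

The case $j=1$ shows that $C$ is disjoint from $T$. The tangent directions to $Q\smallsetminus T$ give a family of lines of dimension at most $(d-1)+(d-2)<2(d-1)$. None of these lies in $\Lambda$, so at each point of $C\cap Q$ the equations of $\Lambda$ restrict to local coordinates on $Q$. The two-dimensional subspaces of the tangent spaces of $X\smallsetminus(Q\cup T)$ give a family of planes of dimension at most $d+2(d-2)<3(d-1)$. None of these lies in $\Lambda$, so the equations have independent differentials at the other points of $C$ as well. Hence $C$ is a smooth curve transverse to $D$, and it is connected by \cite[Th\'eor\`eme~7.1]{jouanolou}.

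Suppose that $C$ lies in a proper closed subset $Z$ defined over $k_1$. The intersection of $Z$ with the inverse image of a suitable hyperplane defined over $k_1$ has dimension at most $d-2$, and it meets $C$. This is excluded by the case $j=1$.

The elements of $S$ have their zeros and poles on $C$ exactly at the points of $C\cap D$. So, by adjunction, $w(C)$ equals the right hand side of \eqref{eq:adjunction}. Finally, the condition of lying in a given subspace of codimension $j$ has codimension $j(d-1)$ in the Grassmannian of $(d-1)$-dimensional subspaces. Hence a generic $A$ satisfies \eqref{eq:general}, and this proves \eqref{eq:adjunction}.
\end{proof}

Set $c=d\cdot d!$, so that our hypothesis reads $p>(3d-2)c$. The following is the form of Albanese's construction that we need. The choice of $V$ is also close to Mumford's notion of linear stability \cite{mumford}.

\begin{proposition}\label{prop:albanese}
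There exists a separating subspace $V\subset F$ with the following properties.
\begin{enumerate}[\upshape(1)]
\item $\Phi(V)<(c+\frac12)(\dim V-4d)$.
\item Every big subspace $W\subseteq V$ of codimension $r\le3d-2$ is separating, and $\Phi(V)-\Phi(W)\le cr$.
\item If $W\subseteq V$ is big and of codimension at most $3d-3$, every prime divisor of $X_W$ is separable over its image in $\PP(W)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $H$ be a very ample divisor on a normal projective model of $F$, and set $V_m=H^0(mH)\subset F$. By \eqref{eq:adjunction} and asymptotic Riemann--Roch we have
\[
\Phi(V_m)=d\,m^dH^d+O(m^{d-1}),\qquad\dim V_m=\frac{m^dH^d}{d!}+O(m^{d-1}).
\]
Set $c'=c+\frac1{3d}$; then $\Phi(V_m)-c'\dim V_m$ tends to $-\infty$. Among the separating subspaces of $V_m$ choose one, $V$, that minimizes $\Phi(V)-c'\dim V$. Since $\Phi$ is positive, $\dim V$ tends to infinity with $m$, and $\Phi(V)<c'\dim V$ for large $m$. So (1) holds if $m$ is large enough.

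If $W$ is as in (2), then \eqref{eq:degree}, \eqref{eq:mult} and (1) give
\begin{equation}\label{eq:small}
[F:k(W)]\le\frac{\deg V}{\dim W-d}<c+\tfrac12<p.
\end{equation}
Hence $W$ is separating. By minimality $\Phi(V)-\Phi(W)\le c'r<cr+1$, which proves~(2).

Let $W$ be as in (3), and let $Q\subset X_W$ be a prime divisor. Since $\dim W>d+1$, the variety $\phi(X_W)$ is not a linear space, so its vertices form a linear space of dimension at most $d-2$. Hence $W_y$ is big for a general point $y\in\phi(Q)$. The degree of $Q$ over $\phi(Q)$ is at most the multiplicity of $\phi_*[X_W]$ along $\phi(Q)$. By \eqref{eq:mult}, Lemma~\ref{lem:monotone} and (2), this multiplicity is
\[
\deg W-\deg W_y\le\Phi(V)-\Phi(W_y)\le(3d-2)c<p.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fibration}]
Take $V$ as in Proposition~\ref{prop:albanese}.

\smallskip
{\bf Case 1.} Every subspace of $V$ of codimension at most $3d-3$ is big.

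Let $k_0\subset k$ be a countable algebraically closed field of definition of $U$, $S$ and $V$. Let $E\subset V$ be a subspace of dimension $d$, generic over $k_0$, and set $F_0=k(E)$. The base locus of $E$ on $X_V$ is finite. Removing it from an open subset common to $U$ and $X_V$ and defined over $k_0$, we obtain a smooth variety $U^\circ$ with a morphism
\[
\pi\colon U^\circ\longrightarrow\PP(E)\simeq\PP^{d-1}.
\]
The fiber over a point $b$ is cut out by the hyperplane $E_b\subset E$. When $b$ is the geometric generic point, $E_b$ is generic over $k_0$. Thus, by Lemma~\ref{lem:bertini}, it cuts out on $X_V$ a smooth connected curve transverse to $D$. This gives a marked curve $(\Gamma,\Sigma)$ over $F_0$ of weight $w(V)$, with function field $F$, such that the elements of $S$ are units outside $\Sigma$.

We claim that every geometric fiber of $\pi$ has a component $C$, at whose generic point $\pi$ is smooth, such that
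\begin{equation}\label{eq:fiber}
w(V)-w(C)\le3(d-1)c.
\end{equation}
It is enough to treat closed points $b$. Indeed, the algebraic closure of the residue field of any point is isomorphic to $k$ over a countable field of definition of all the data.

Set $N=\dim V$. The subspaces of dimension $d$ containing $E_b$ form a projective space of dimension $N-d$, so
\[
\trdeg_{k_0}E_b\ge d(N-d)-(N-d)=(d-1)(N-d).
\]
For a subspace $W$ with $E_b\subseteq W\subseteq V$, of codimension $r$ in $V$, set
\[
\delta(W)=(d-1)r-\trdeg_{k_0}W.
\]
Since $\trdeg_{k_0}E_b\le\trdeg_{k_0}W+(d-1)(N-r-d+1)$, we have $\delta(W)\le d-1$.

Among the subspaces $W$ with $\delta(W)\ge r/3$, which include $V$ itself, choose one with $r$ maximal. Then $r\le3(d-1)$, so $W$ is big. If $E_b\subseteq W'\subsetneq W$ and $W'$ has codimension $j\le3$ in $W$, maximality gives
\[
\delta(W')<\frac{r+j}3\le\delta(W)+1.
\]
Hence $\delta(W')\le\delta(W)$, that is, $\trdeg_{k_0}W'\ge\trdeg_{k_0}W+j(d-1)$. Therefore $A=E_b$ satisfies \eqref{eq:general}, with $k_1$ the algebraic closure of the field of definition of $W$ over $k_0$.

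By Proposition~\ref{prop:albanese} we can apply Lemma~\ref{lem:bertini}: the subspace $E_b$ cuts out on $X_W$ a smooth connected curve $C$ with $w(C)=w(W)$. This curve meets every dense open subset defined over $k_1$. In particular it meets one that is common to $U$, $X_V$ and $X_W$, and on which $W$ generates the line bundle defined by $V$. So $C$ gives a generically reduced component of $\pi^{-1}(b)$, and $\pi$ is smooth at its generic point. Finally,
\[
w(V)-w(W)\le\Phi(V)-\Phi(W)\le cr\le3(d-1)c,
\]
and the claim is proved.

Now let $R$ be the strict henselization of the ring of a divisorial valuation of $F_0$. Pull back $\pi$ along $\operatorname{Spec}R\to\PP(E)$. The component $C$ of the geometric special fiber is defined over the residue field of $R$, since this is separably closed. Let $\cC$ be obtained by removing the nonsmooth locus and the other components of the special fiber. As $3(d-1)c<p-c<p-2$, inequality \eqref{eq:fiber} and Lemma~\ref{lem:degeneration}(2) show that the inertia group of the level field at this valuation has order prime to $p$.

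\smallskip
{\bf Case 2.} Some subspace of $V$ of codimension at most $3d-3$ is not big.

Then there is a big subspace $W\subseteq V$ of codimension at most $3d-4$ with a hyperplane $W'$ that is not big. The field $k(W')$ has dimension $d-1$. Choose $s_0,\dots,s_{d-1}\in W'$ such that the ratios $s_i/s_0$ for $i>0$ form a separating transcendence basis of $k(W')$. Choose $s_d\in W\smallsetminus W'$, and set $t=s_d/s_0$, so that $k(W)=k(W')(t)$. Let $F_0$ be the algebraic closure of $k(W')$ in $F$. By \eqref{eq:small} we have $[F:F_0(t)]<p$. Hence $F$ is the function field of a regular, projective, geometrically integral curve $\Gamma$ over $F_0$. Let $g$ be its arithmetic genus, $\Sigma$ the reduced divisor of the zeros and poles of the elements of $S$, and $n$ the degree of $\Sigma$. Some $f_i$ is not in $F_0$, so $n\ge3$.

Consider the nonzero rational form $\omega=d(s_1/s_0)\wedge\dots\wedge d(s_d/s_0)$. On the smooth locus of $X=X_W$, the product $s_0^{d+1}\omega$ is a regular section of $K_X+(d+1)M$; call $J$ its divisor. By \eqref{eq:adjunction} and Lemma~\ref{lem:monotone},
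\[
(J+D)\cdot M^{d-1}=w(W)+2\deg W\le2\Phi(V).
\]
The form $\omega$ also gives the rational section $dt$ of the dualizing sheaf of $\Gamma$, which we use to compute $2g-2+n$.

At a pole of $t$ the ramification index and the residue degree are less than $p$, so $dt$ has a pole there, and the contribution of this point is not positive. At any other closed point of $\Gamma$ all the ratios $s/s_0$ with $s\in W$ are regular, and the valuation is trivial on $k(W')$. So this point corresponds to a prime divisor $Q$ of $X$ along which $s_0$ generates $M$. Its contribution is $[k(Q):F_0]$ times the coefficient of $Q$ in $J+D$. Since linear projection does not increase degrees, and the image of $Q$ in $\PP(W')$ is nondegenerate of dimension $d-1$, we have
\[
Q\cdot M^{d-1}\ge[k(Q):k(W')]\,(\dim W'-d+1)\ge[k(Q):F_0]\,(\dim W-d).
\]
Summing over $Q$ and using Proposition~\ref{prop:albanese}(1), we get
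\[
2g-2+n\le\frac{2\Phi(V)}{\dim W-d}<2c+1.
\]

Now $p>4c\ge16$. So $n<p$, and $\Sigma$ is \'etale over $F_0$. Furthermore $2g<p-1$. By Tate's theorem \cite{tate}, the difference between $g$ and the genus of the normalization of $\Gamma_{\overline{F_0}}$ is a multiple of $(p-1)/2$, so $\Gamma$ is smooth. Thus $(\Gamma,\Sigma)$ is a marked curve of weight less than $p-2$, and its level field is tame by Lemma~\ref{lem:degeneration}(1).
\end{proof}

\section{The resolution theorem}\label{sec:resolution}

We can now prove our main result.

\begin{theorem}\label{thm:resolution}
Let $X$ be a variety of dimension $d$ over an algebraically closed field of characteristic $p>d(3d-2)\cdot d!$, and let $Z\subsetneq X$ be a closed subset. Then there exists a projective birational morphism $X'\to X$ such that $X'$ is smooth and the inverse image of $Z$ is the support of a simple normal crossing divisor.
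\end{theorem}

We will use the following case of Gabber's modification theorem \cite[Expos\'e~VIII, Theorem~1.1 and Expos\'e~VI, Theorem~3.2]{gabber}. Let $(Y,\Delta)$ be a projective toroidal pair, with a generically free action of a finite group $G$ whose stabilizers at closed points have order prime to $p$. Then there are an equivariant projective birational morphism $Y'\to Y$ and an invariant divisor $\Delta'\subset Y'$ containing the inverse image of $\Delta$, such that $(Y'/G,\Delta'/G)$ is a toroidal pair.

\begin{proof}
For $d\le1$ it is enough to normalize, so let $d\ge2$ and proceed by induction. A resolution over an algebraically closed extension of $k$ spreads out over a $k$-variety, and specializes to a resolution over $k$ at a general closed point. Hence we may assume that $k$ is uncountable.

By Nagata's compactification theorem and Chow's lemma we may assume that $X$ is projective, and after blowing up $Z$, that $Z$ is the support of a Cartier divisor. Embed $X$ in a projective space with coordinates $x_0,\dots,x_m$, so that no $x_i$ vanishes on $X$ and $x_0$ vanishes on $Z$. Apply Theorem~\ref{thm:fibration} to $F=k(X)$ and $S=\{x_i/x_0\}$. We obtain a marked curve $(\Gamma,\Sigma)$ over $F_0$, whose level field $F_1$ is tame over $F_0$. Set $G=\operatorname{Gal}(F_1/F_0)$.

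The curve defines an $F_1$-point of $\overline M$. Choose a normal projective model $B_1'$ of $F_1$, on which $G$ acts, such that this point extends to a morphism $B_1'\to\overline M$. Thus $\Gamma_{F_1}$ extends to a stable pointed curve over $B_1'$. Let $B^\circ$ be a dense open subset of $B_1'/G$, over which $B_1'$ is \'etale, the curve is smooth, and the elements of $S$ are units away from the marked sections.

By induction there is a smooth projective variety $B$ with a birational morphism to $B_1'/G$, such that the complement of the inverse image of $B^\circ$ is a simple normal crossing divisor. Let $B_1$ be the normalization of $B$ in $F_1$, and $\Delta_1\subset B_1$ the inverse image of this divisor. The cover $B_1\to B$ is \'etale outside $\Delta_1$ and tamely ramified along it. By Abhyankar's lemma \cite[Theorem~2.3.2]{grothendieck-murre} the pair $(B_1,\Delta_1)$ is toroidal, and the stabilizers of $G$ on $B_1$ have order prime to $p$.

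Let $Y\to B_1$ be the pullback of the stable curve along $B_1\to B_1'$. Let $\Delta\subset Y$ be the union of the marked sections and the inverse image of $\Delta_1$. Near a node of a fiber, $Y$ is \'etale locally given by $uv=h$, where $h$ is a function on the base which is a unit outside $\Delta_1$. It follows that $(Y,\Delta)$ is toroidal, see \cite{abramovich-dejong}. The scheme of isomorphisms between two stable pointed curves is finite, and $B_1$ is normal, so the action of $G$ on $\Gamma_{F_1}$ extends to $Y$. It is generically free, and its stabilizers are contained in the stabilizers on $B_1$.

Gabber's theorem now gives a projective toroidal pair with function field $k(Y)^G=F$, outside whose boundary the elements of $S$ are units. By toroidal desingularization \cite{niziol}, followed by blowups of strata, we may assume that this pair consists of a smooth variety and a simple normal crossing divisor.

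The fractional ideal generated by the $x_i/x_0$ is locally generated by monomials in the equations of the boundary. So it becomes invertible after a sequence of blowups of strata \cite{goward}. Call $X'$ the resulting smooth projective variety. The birational map $X'\dashrightarrow X$ is then a morphism. The inverse image of $Z$ is a divisor, and it is contained in the boundary, because outside the boundary no coordinate $x_i$ vanishes. Hence it has simple normal crossings.
\end{proof}

In particular, we have the following.

\begin{corollary}
Over an algebraically closed field of characteristic $p>d(3d-2)\cdot d!$, every projective model of a $d$-dimensional function field is dominated by a smooth projective model.\qed
\end{corollary}

For instance, fourfolds have resolutions in characteristic $p>960$, and fivefolds in characteristic $p>7800$.

\end{document}
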